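# A rank-one transformation with simple Lebesgue spectrum and almost linear word complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a rank-one transformation of a probability space with simple Lebesgue spectrum. This disproves the conjecture of Klemes and Reinhold that every rank-one transformation has singular spectrum. The symbolic model of our example has word complexity $n^{1+o(1)}$, and its complexity can be made arbitrarily close to linear along a subsequence. We also show that countable Lebesgue spectrum occurs below every superlinear complexity bound, which is optimal.

## 1. Introduction

Let $p(n)$ be the number of words of length $n$ in a subshift. How random can a subshift be when $p$ grows slowly?

Ferenczi [Fe] showed that a mixing rank-one subshift can have quadratic complexity. Creutz, Pavlov and Rodock [CPR] obtained $p=o(f)$ whenever $f(n)/n$ is nondecreasing and $\sum 1/f(n)<\infty$. Creutz [Cr] then found the threshold for mixing. It is compatible with $p=o(f)$ whenever $f(n)/n\to\infty$, whereas $\liminf p(n)/n<\infty$ forces every ergodic measure to be partially rigid.

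We study a property much stronger than mixing. An invertible probability-preserving transformation $T$ has *Lebesgue spectrum of multiplicity $k$* if its Koopman operator on the space $L^2_0$ of mean-zero functions is a direct sum of $k$ bilateral shifts. The spectrum is *simple Lebesgue* if $k=1$, and *countable Lebesgue* if $k=\infty$, as for Bernoulli shifts.

Whether a rank-one transformation can have Lebesgue spectrum is a long-standing problem. Singular spectrum was proved by Bourgain [Bo] for Ornstein's random constructions, by Klemes [Kl] for the staircase, and by Klemes and Reinhold [KR] whenever the cutting parameters satisfy $\sum r_n^{-2}=\infty$. Klemes and Reinhold conjectured that the spectrum is always singular; see also [A1].

Constructions with simple Lebesgue spectrum have been presented for rank-one flows [P1] and for infinite-measure transformations [A2]. OpenAI [O1] recently solved Banach's problem by constructing a diffeomorphism of the three-torus with simple Lebesgue spectrum. None of these statements concerns rank-one transformations of a probability space or bounds word complexity.

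**Theorem A.** *Let $f(n)/n\to\infty$ and $\omega(n)\to\infty$. There is a rank-one transformation of a probability space with simple Lebesgue spectrum whose symbolic model satisfies*
$$p(n)\le n(\log n)^{\omega(n)}\ \text{ for all large }n,\qquad \liminf_{n\to\infty}\frac{p(n)}{f(n)}=0.$$

**Theorem B.** *Let $f(n)/n\to\infty$. There is a binary subshift with $p(n)=o(f(n))$ carrying an invariant probability measure with countable Lebesgue spectrum.*

Lebesgue spectrum implies mixing. By Creutz's lower bound, Theorem B and the $\liminf$ assertion of Theorem A are therefore optimal. Mixing rank-one transformations have minimal self-joinings [Ki], so the example in Theorem A is also prime and commutes only with its powers. We do not determine whether *simple* Lebesgue spectrum is compatible with $p=o(f)$ for every superlinear $f$.

**Method and credit.** The main step, Proposition 6, constructs exponential sums $|S|^{-1/2}\sum_{t\in S}e^{2\pi it\theta}$ of almost constant modulus in which the smallest gap of $S$ is almost equal to its average gap. The gap condition is what makes the invariant measure finite.

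We use three ideas from OpenAI's work on flat Littlewood polynomials [O2]: sampling a function on a torus along quadratic phases, balancing weights by products of linear forms, and packing frequencies by hypergraph matchings. Section 3 develops these into a quantitative statement about many characters simultaneously. We obtain the gap condition by treating the position of a block modulo the basic gap as one more group coordinate. This is related to the cyclic rotations in [P2].

The use of long spacers to control complexity comes from [CPR]. Theorem B uses the Rudin–Shapiro mechanism for producing Lebesgue components, as in [MN]. No result of [O1], [O2], [P1] or [A2] is assumed.

## 2. Preliminaries

Write $\mathbb T=\mathbb R/\mathbb Z$, $e(t)=e^{2\pi it}$ and $[N]=\{0,\dots,N-1\}$. For a finite set $S\subset\mathbb Z$, a sequence $z:[L]\to G$ in a compact abelian group, and a character $\chi$ of $G$, put
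$$P_S(\theta)=|S|^{-1/2}\sum_{t\in S}e(t\theta),\qquad \hat z_\chi(\alpha)=L^{-1/2}\sum_{j\in[L]}\chi(z(j))e(j\alpha).$$
Both have $L^2$ norm one. We identify $a\in\mathbb Z^d$ with the character $e(a\cdot y)$ of $\mathbb T^d$.

Let $R\ge0$ be a trigonometric polynomial of degree less than $M$. Comparing Fourier coefficients gives
$$\int R(\theta)g(M\theta)\,d\theta=\int R\int g\qquad(g\in L^1(\mathbb T)).\tag{1}$$
Likewise, if the integers $t_i$ are at least $M$ apart and $|c_i|\le1$, then
$$\int R(\theta)\Big|L^{-1/2}\sum_{i\in[L]}c_ie(t_i\theta)\Big|^2d\theta\le\int R.\tag{2}$$

Our first lemma is a quantitative form of the Frankl–Rödl–Pippenger theorem, in Kahn's fractional formulation [Ka]. In a finite hypergraph with edge weights $t\ge0$, the *load* of a set of vertices is the total weight of the edges containing it. Write $|t|$ for the total weight.

**Lemma 1.** *Let $r\ge2$ and $0<\gamma\le1/2$. A weighted $r$-uniform hypergraph with vertex loads at most $1$ and pair loads at most $\gamma^{r+6}$ has a matching of size at least $(1-O_r(\gamma))|t|$.*

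*Proof.* Let $\psi(\delta)\in[0,1]$ be the least number such that a matching of size at least $(1-\psi(\delta))|t|$ always exists when vertex loads are at most $1$ and pair loads are at most $\delta$. Suppose $\delta\le\gamma^6$. Put $\rho=\exp(-\gamma)$, and write $t(v)$ for the load of $v$.

Independently, pick each edge $E$ with probability $1-\rho^{t(E)}$ and mark each vertex $v$ with probability $1-\rho^{1-t(v)}$. The picked edges that meet no other picked edge form a matching of expected size at least
$$(1-\rho)\rho^r|t|=(1-\rho-O(\gamma^2))|t|.$$

A vertex *survives* if it is unmarked and lies in no picked edge. Any $k\le2r$ vertices all survive with probability between $\rho^k$ and $\rho^k(1+O(\delta))$. Put
$$L_v=\rho^{1-r}\sum_{E\ni v}t(E)\,\mathbf 1[E\setminus\{v\}\text{ survives}].$$
Then $\mathbb EL_v\ge t(v)$. Pairs of edges through $v$ that share another vertex have total product weight $O(\delta t(v))$, so $\mathbb EL_v^2\le t(v)^2+O(\delta t(v))$. Hence $\mathbb E(L_v-t(v))^2=O(\delta t(v))$.

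Call $v$ *heavy* if $L_v>1+\gamma^2$. Since $L_v=O(1)$, Chebyshev's inequality gives $\mathbb E\sum_{v\text{ heavy}}L_v=O(\gamma^2)|t|$.

Keep the edges whose vertices all survive and are not heavy, with weights $\rho^{1-r}t(E)/(1+\gamma^2)$. These edges avoid all picked edges. Their vertex loads are at most $1$, their pair loads are at most $\rho^{-r}\delta$, and their expected total weight is at least $(\rho-O(\gamma^2))|t|$. Therefore
$$\psi(\delta)\le\rho\,\psi(\rho^{-r}\delta)+O(\gamma^2).$$
Starting from $\delta=\gamma^{r+6}$, we may iterate this $\lceil\gamma^{-1}\log(1/\gamma)\rceil$ times. The result is $\psi(\gamma^{r+6})=O(\gamma)$. ∎

For $0<|\gamma|\le1/2$, let
$$C_{N,\gamma}(\alpha)=N^{-1/2}\sum_{j\in[N]}e\Big(j\alpha-\frac{\gamma j^2}{2N}\Big).$$
Let $\widetilde C_{N,\gamma}$ have the same argument, with modulus $|\gamma|^{-1/2}$ on the open interval between $0$ and $\gamma$ (modulo $1$), and modulus zero elsewhere. Throughout, the argument of zero is taken to be zero.

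**Lemma 2.** $\|C_{N,\gamma}-\widetilde C_{N,\gamma}\|_2=O((N|\gamma|)^{-1/4})$.

*Proof.* By symmetry take $\gamma>0$, and represent $\alpha$ with $|\alpha-\gamma/2|\le1/2$. The phase has monotone derivative of modulus at most $3/4$. By van der Corput's lemma [Ti, Lemma 4.8], the sum differs from the corresponding integral by $O(1)$. With $K=\sqrt{N/\gamma}$, this gives
$$|C_{N,\gamma}(\alpha)|=\gamma^{-1/2}\Big|\int_{-\alpha K}^{(\gamma-\alpha)K}e(-u^2/2)\,du\Big|+O(N^{-1/2}).$$
The complete Fresnel integral has modulus $1$, and its tail beyond $x\ge0$ is $O((1+x)^{-1})$. Thus the displayed integral has modulus
$$\mathbf 1_{(0,\gamma)}(\alpha)+O\big((1+K\operatorname{dist}(\alpha,\{0,\gamma\}))^{-1}\big).$$
The squared $L^2$ error is $O((\gamma K)^{-1}+N^{-1})$. ∎

## 3. Prescribing Fourier supports

**Lemma 3.** *Let $A\subset\mathbb Z^d\setminus\{0\}$ be a finite set of pairwise nonparallel vectors. For $a\in A$, let $I_a\subset[0,1]$ be an interval of length $w_a>0$. There is $C$ such that, for every $0<\varepsilon\le1/2$, there are a sequence $z:[L]\to\mathbb T^d$ with $2\le L\le\varepsilon^{-C}$ and measurable sets $E_a\subset\mathbb T$ satisfying*
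$$\big\||\hat z_a|-w_a^{-1/2}\mathbf 1_{E_a}\big\|_2\le\varepsilon,\qquad E_a\cap E_b=\varnothing\ \text{ whenever }I_a\cap I_b=\varnothing.\tag{3}$$

Since $\|\hat z_a\|_2=1$, condition (3) implies $|E_a|\ge(1-\varepsilon)^2w_a$.

*Proof.* Enlarging $d$ and $A$ if necessary, assume $r=|A|\ge2$. Let $\eta$ be small. Implied constants may depend on $A$ and the $w_a$. We obtain error $O(\eta)$ with $L\le\eta^{-O(1)}$.

**Step 1: boxes with prescribed volumes.** Choose $u_a\in\mathbb R^d$ orthogonal to $a$ and to no other member of $A$. Put
$$v_a=u_a+\frac{\eta w_a}{|a|^2\prod_{b\ne a}|a\cdot u_b|}\,a,$$
and list these vectors as $v_1,\dots,v_r$. For every $a\in A$,
$$\prod_l|a\cdot v_l|=\eta w_a(1+O(\eta)),\qquad \eta\ll|a\cdot v_l|\ll1.$$
Let $\tau$ be a sufficiently high fixed power of $\eta$. Let $Q_a\subset\mathbb R^r$ be the open box whose $l$th side runs between $0$ and $\tau a\cdot v_l$. With $V=\eta\tau^r$, we have $|Q_a|=Vw_a(1+O(\eta))$. Write $Q_a'=(1-\eta)Q_a$.

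**Step 2: packing.** For $\xi\in(\mathbb T^d)^r$, put $\pi_a\xi=(a\cdot\xi_l)_l\in\mathbb T^r$. Under Haar measure, the points $\pi_a\xi$ are uniform and pairwise independent, because the vectors in $A$ are pairwise nonparallel.

Divide $\mathbb T^r$ into cubes of side $1/\lceil\tau^{-1/2}\rceil$. Independently for each cube, choose a uniform label in $[0,1]$ and, for each $a$, a uniformly random translate of the grid tiling by copies of $Q_a$. An *$a$-tile* is a tile of this grid that lies inside its cube, provided that the cube's label belongs to $I_a$. Define
$$f_a(x)=\eta^{-r}w_a^{-1}\,\mathbf 1[x+Q_a'\text{ lies in an }a\text{-tile}],$$
and let $m_a(x)$ be the Haar conditional mean of $\prod_{b\ne a}f_b(\pi_b\xi)$ given $\pi_a\xi=x$. Put $K=\prod_a\eta^{-r}w_a^{-1}=\eta^{-O(1)}$.

Outside an $O(\tau)$-neighbourhood of the cube boundaries, $f_a(x)$ has expectation $1$ and depends only on the choices in the cube containing $x$. Any at most $2r$ pairwise independent uniform points avoid this neighbourhood and lie in distinct cubes with probability $1-O(\tau^{1/2})$.

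Apply this first to the points $\pi_b\xi$. Then apply it to the points $\pi_b\xi,\pi_b\xi'$ with $b\ne a$, where $\xi,\xi'$ are conditionally independent given their common image under $\pi_a$. These points are again pairwise independent. We obtain
$$\mathbb E\int\prod_af_a(\pi_a\xi)\,d\xi\ge1-O(\tau^{1/2}),\qquad \mathbb E\int(m_a-1)^2=O(K^2\tau^{1/2}).$$

Let $\kappa$ be the measure $\prod_af_a(\pi_a\xi)\,d\xi$ restricted to the set where $m_a(\pi_a\xi)\le1+\eta$ for every $a$. Its expected mass is at least $1-O(K^3\eta^{-2}\tau^{1/2})\ge1-\eta$. Fix a realization with mass at least $1-\eta$.

Form an $r$-partite hypergraph whose $a$th part consists of the $a$-tiles. For $\kappa$-almost every $\xi$, the tiles containing the boxes $\pi_a\xi+Q_a'$ form an edge. Weight the edges by $\kappa$.

For a given $a$-tile, the points $x$ with $x+Q_a'$ inside it form a set of volume $\eta^r|Q_a|$. Vertex loads are therefore at most
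$$(1+\eta)|Q_a|/w_a\le(1+O(\eta))V.$$
Pair loads are $O(KV^2)$ by pairwise independence. Normalize the weights and apply Lemma 1 with $\gamma=\eta$. After discarding surplus edges, we get points $\xi^0,\dots,\xi^{n-1}$ with $nV=1+O(\eta)$ such that, for each $a$, the boxes $\pi_a\xi^t+Q_a'$ lie in distinct $a$-tiles.

Let $B_a$ be the union of these disjoint boxes. If $I_a\cap I_b=\varnothing$, then $B_a$ and $B_b$ lie in different cubes, so they are disjoint.

**Step 3: the sequence.** For $j_1,\dots,j_r\in[N]$ and $t\in[n]$, put
$$z\Big(\sum_lN^{l-1}j_l+N^rt\Big)=-\sum_l\Big(j_l\xi_l^t+\frac{(1-\eta)\tau j_l^2}{2N}v_l\Big).$$
With $\gamma_{a,l}=(1-\eta)\tau a\cdot v_l$, we have
$$\hat z_a(\alpha)=n^{-1/2}\sum_te(N^rt\alpha)\prod_{l=1}^rC_{N,\gamma_{a,l}}(N^{l-1}\alpha-a\cdot\xi_l^t).$$

Replace $C$ by $\widetilde C$ in the order $l=r,\dots,1$. At step $l$, the factors already replaced are bounded by $\eta^{-O(1)}$. The squared modulus of the product of the lower factors has degree less than $N^{l-1}$ and integral $1$. By (1) and Lemma 2, the total $L^2$ error is at most $\eta^{-O(1)}N^{-1/4}$. This is at most $\eta$ for a suitable integer $2\le N\le\eta^{-O(1)}$.

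After the replacement, the terms with different $t$ have disjoint supports. Their sum has modulus $(n|Q_a'|)^{-1/2}=w_a^{-1/2}(1+O(\eta))$ on
$$E_a=\{\alpha:(\alpha,N\alpha,\dots,N^{r-1}\alpha)\in B_a\},$$
and vanishes elsewhere. ∎

We need two consequences. An integer vector is *primitive* if its coordinates have greatest common divisor $1$. Parallel primitive vectors are equal or opposite.

**Lemma 4.** *Consider finitely many characters of $(\mathbb Z/H\mathbb Z\times\mathbb T^m)^q$ of the form*
$$\chi_{a,b,n}(x,y)=e(nx_b/H+a\cdot y_b),\qquad b\in[q],\quad a\text{ primitive},$$
*no two of which are equal or mutually inverse. Assign to each an interval $I_\chi\subset[0,1]$ of length $w_\chi>0$. Then (3) can be achieved for these characters, for every $\varepsilon>0$, by a finite sequence in this group.*

*Proof.* The function $g_n(\xi)=e(n\lfloor H\xi\rfloor/H)$ on $\mathbb T$ has norm $1$. Its Fourier coefficients are supported on $n+H\mathbb Z$, since $g_n(\xi+1/H)=e(n/H)g_n(\xi)$. For $\chi=\chi_{a,b,n}$, choose a finite set $K_\chi$ of nonzero coefficients that omits squared mass at most $\eta^2$.

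For $k\in K_\chi$, place $(k,a)$ in the $b$th block of $\mathbb Z^{(1+m)q}$. These vectors are primitive, and the hypothesis makes them pairwise nonparallel. Assign them disjoint subintervals of $I_\chi$ of lengths $w_\chi|\hat g_n(k)|^2$. Lemma 3, with accuracy $\eta/\max|K_\chi|$, gives a sequence $(\xi(j),y(j))$ and sets $E_{\chi,k}$.

Translating this sequence by a constant does not change the moduli of its transforms. Averaging over translations, we may assume that every omitted Fourier tail has mean square $O(\eta^2)$ along the sequence. The constant depends only on the number of characters $\chi$.

Set $x_b(j)=\lfloor H\xi_b(j)\rfloor$ and $z=(x,y)$. By Parseval, $\hat z_\chi$ is within $O(\eta)$ in $L^2$ of a sum of functions with moduli $w_\chi^{-1/2}\mathbf 1_{E_{\chi,k}}$. Their supports are disjoint. Take $E_\chi=\bigcup_kE_{\chi,k}$ and $\eta$ small. ∎

**Lemma 5.** *Let $A\subset\mathbb Z^m$ be a finite set of primitive vectors, let $\eta>0$, and let $q_0$ be a positive integer. There are $C$ and sequences $\phi_r:[N_r]\to(q_r^{-1}\mathbb Z/\mathbb Z)^m$, $r\ge1$, with*
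$$q_{r-1}\mid q_r,\qquad N_r\ge2,\qquad N_r,q_r\le(r+1)^C,$$
*such that for every $\ell$ the sequence*
$$\phi(j_1+N_1j_2+\dots+N_1\cdots N_{\ell-1}j_\ell)=\sum_{r\le\ell}\phi_r(j_r)$$
*satisfies $\||\hat\phi_a|^2-1\|_1\le\eta$ for all $a\in A$.*

*Proof.* Since $|\hat z_{-a}(\alpha)|=|\hat z_a(-\alpha)|$, we may keep just one vector from each opposite pair. Lemma 3 with every $I_a=[0,1]$ gives $\||\hat z_a|^2-1\|_1\le4\varepsilon$. Rounding $z$ to a grid of mesh $1/q$ changes this quantity by $O_A(1/q)$. We can therefore choose $\phi_r$ with error at most $\eta/(2r^2)$ and with the stated bounds, taking each $q_r/q_0$ to be a power of two.

Now $\hat\phi_a(\alpha)=\prod_r\widehat{(\phi_r)}_a(N_1\cdots N_{r-1}\alpha)$. By telescoping and (1), the error of the product is at most the sum of the errors. ∎

## 4. Flat polynomials with a gap condition

**Proposition 6.** *For every $0<\varepsilon\le1/4$ there are integers $m,C$ with the following property. Let $H\ge C$ be an integer, and let $R\ge0$ be an even trigonometric polynomial of degree less than $H$ with $\int R=1$. Then there are finite sets $S\subset\mathbb Z$, of arbitrarily large cardinality and with $\min S=0$, such that:*

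**(a)** *all gaps of $S$ are at least $H-m$, and $\max S+H\le(1+\varepsilon)H|S|$;*

**(b)** $\displaystyle\int_\varepsilon^{1-\varepsilon}\big||P_S|^2-1\big|\,R\le\varepsilon$;

**(c)** *for every $n\ge H$, the sequence $\mathbf 1_S\in\{0,1\}^{\mathbb Z}$ has at most $n(\log n)^C$ subwords of length $n$.*

*Proof.* Put $\|g\|_*^2=\int_\varepsilon^{1/2}|g|^2R$. Implied constants in this proof are absolute. We will obtain
$$\big\||P_S|-1\big\|_*=O(\delta).\tag{4}$$
By Cauchy–Schwarz and evenness, this gives (b) when $\delta$ is a sufficiently small constant multiple of $\varepsilon$.

The set $S$ will consist of long progressions of difference $H$, with each point displaced by at most $m$. Away from $\theta=0$, we expand $P_S$ into terms indexed by torus characters. We then use Lemma 4 to make these terms approximately unimodular on disjoint sets that almost cover the frequency range.

### Step 1: the displacements

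For $y\in\mathbb T^m$, let $s(y)$ be the number of coordinates lying in $[0,1/2)$. Expand
$$e(\theta s(y))=\sum_{a\in\mathbb Z^m}c_a(\theta)e(a\cdot y)\quad\text{in }L^2(\mathbb T^m).$$
The number $|c_a(\theta)|^2$ is a product over the coordinates of $a$. A zero coordinate contributes $\cos^2\pi\theta$, an odd coordinate $k$ contributes $4\sin^2(\pi\theta)/(\pi k)^2$, and a nonzero even coordinate contributes $0$.

Among vectors with a given number of nonzero coordinates, the functions $|c_a|^2$ are thus multiples of one function, and they have a common maximizer on $[\varepsilon,1/2]$. It follows that $\sum_a\sup_{[\varepsilon,1/2]}|c_a|^2\le m+1$. It also follows that the vectors with no coordinate $\pm1$ contribute at most
$$(m+1)\big(1-8\pi^{-2}\sin^2\pi\varepsilon\big)^m$$
to this sum. We can therefore fix $m$ and a finite set $A$ of primitive vectors such that $c_a\ne0$ on $(0,1/2)$ for $a\in A$, and
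$$\sum_{a\notin A}\ \sup_{[\varepsilon,1/2]}|c_a|^2\le\delta^2.\tag{5}$$

### Step 2: the pattern inside a block

Choose $u\in\mathbb Z^m$ with $\nu_a:=a\cdot u\ne0$ for all $a\in A$. Choose a positive common multiple $q$ of the numbers $2\nu_a$ such that $q^{-1/2}\sum_a|\nu_a|\le\delta$. Put $\eta=\delta/(q^2|A|)$.

For $b\in[q]$, the real interval
$$J_{a,b}=\{\nu_at:b/q<t<(b+1)/q\}$$
contains no point of $\frac12\mathbb Z$. Put $\Gamma_{a,b}(\alpha)=C_{N_0,\nu_a/q}(\alpha-\nu_ab/q)$, and define $\widetilde\Gamma_{a,b}$ in the same way from $\widetilde C$. By Lemma 2, fix $N_0$ so that $\|\Gamma_{a,b}-\widetilde\Gamma_{a,b}\|_2\le\eta$ for all $a,b$.

The function $|\Gamma_{a,b}-\widetilde\Gamma_{a,b}|^2$ is piecewise continuous. It therefore has a trigonometric polynomial majorant $G_{a,b}$ of integral at most $2\eta^2$. Let $D\ge1$ bound the degrees and suprema of these majorants.

Apply Lemma 5 with accuracy $\eta^2/D$ and $q_0=2qN_0$. For large $\ell$, let $N=N_0N_1\cdots N_\ell$, and define $\psi_b:[N]\to\mathbb T^m$ by
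$$\psi_b(j_0+N_0j)=-\Big(\frac{bj_0}{q}+\frac{j_0^2}{2qN_0}\Big)u+\phi(j)\qquad(j_0\in[N_0]).$$
Its transform at $a$ is $\Psi_{a,b}(\alpha)=\Gamma_{a,b}(\alpha)\hat\phi_a(N_0\alpha)$. By our choices,
$$\int G_{a,b}(\alpha)|\hat\phi_a(N_0\alpha)|^2d\alpha\le3\eta^2.\tag{6}$$

Let $\widetilde\Psi_{a,b}$ have the argument of $\Psi_{a,b}$ and modulus $(q/|\nu_a|)^{1/2}\mathbf 1_{J_{a,b}+\mathbb Z}$. From (6) and $\||\hat\phi_a|-1\|_2\le\eta$, we get
$$\|\Psi_{a,b}-\widetilde\Psi_{a,b}\|_2\le3\sqrt q\,\eta.\tag{7}$$

Apart from $\ell$, which is chosen last, everything so far depends only on $\varepsilon$. We require $H\ge2\pi m|A|/\delta$.

### Step 3: the offsets of the blocks

Let $\Theta=\{\theta\in[\varepsilon,1/2):qH\theta\notin\mathbb Z\}$. Call $(a,b,n)\in A\times[q]\times\mathbb Z$ *active at* $\theta\in\Theta$ if
$$H\theta\in n+J_{a,b}.$$
For given $a,b,\theta$, at most one $n$ qualifies. Let $\mathcal A$ be the finite set of triples that are active somewhere. We record three facts.

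1. A triple in $\mathcal A$ determines $k=\lfloor H\theta\rfloor$, because $n+J_{a,b}$ contains no integer.

2. Fix $a$ and $\theta$. The values of $n$ in the active triples run exactly once through the integers for which $H\theta-n$ lies between $0$ and $\nu_a$. This set of integers, denoted $\mathcal N(a,k)$, has $|\nu_a|$ elements and depends only on $a$ and $k$.

3. No two of the characters $\chi_{a,b,n}$, $(a,b,n)\in\mathcal A$, are equal or mutually inverse.

To prove the third fact, suppose that $(a,b,n)$ is active at $\theta$, that $(\pm a,b,n')$ is active at $\theta'$, and that $\pm n'=n-lH$ for an integer $l$. Then $H\theta$ and $H(l\pm\theta')$ both lie in $n+J_{a,b}$. This interval contains no multiple of $H/2$, so $l\pm\theta'\in(0,1/2)$. Hence the sign is positive and $l=0$, and the triples coincide.

For each value of $k$ that occurs, choose $\theta_k\in\Theta$ with $\lfloor H\theta_k\rfloor=k$. Choose intervals
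$$I(k,a,n)\subset[0,1],\qquad a\in A,\quad n\in\mathcal N(a,k),$$
of lengths $|c_a(\theta_k)|^2/|\nu_a|$, disjoint for each fixed $k$. This is possible because, by (5), their total length lies in $[1-\delta^2,1]$.

Assign $I(k,a,n)$ to $\chi_{a,b,n}$, where $k$ is given by the first fact. Apply Lemma 4 with accuracy $\delta^2/|\mathcal A|$. We obtain a sequence
$$z(i)=(x_{i,b},y_{i,b})_{b\in[q]},\qquad i\in[L],\quad x_{i,b}\in[H],$$
sets $E_\chi$, and functions $\widetilde z_\chi$ such that
$$\|\hat z_\chi-\widetilde z_\chi\|_2\le\frac{\delta^2}{|\mathcal A|},\qquad |\widetilde z_\chi|=\frac{|\nu_a|^{1/2}}{|c_a(\theta_k)|}\mathbf 1_{E_\chi}.\tag{8}$$

The sets $E_\chi$ belonging to the triples active at $\theta$ are disjoint. Their union $E(\theta)$ has measure $1-O(\delta^2)$ and depends only on $\lfloor qH\theta\rfloor$. Nothing in this step depends on $\ell$.

### Step 4: the set

Put $N'=\lfloor\varepsilon N\rfloor$ and $M=(N+N')H$, with $\ell$ so large that $N'\ge D+2$. For $b\in[q]$, $i\in[L]$ and $j\in[N]$, define
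$$t(b,i,j)=(bL+i)M+x_{i,b}+jH,\qquad Y(b,i,j)=y_{i,b}-\frac{b\,x_{i,b}}{qH}u+\psi_b(j).$$
For a point $y\in\mathbb T^m$ to be chosen, let
$$S=\{t(b,i,j)+s(y+Y(b,i,j))\}.$$
The integers $t(b,i,j)$ are at least $H$ apart, and $0\le s\le m<H$. Thus $|S|=qLN$, the gaps are at least $H-m$, and $S\subset[0,qLM-H]$. Translating $S$ to have minimum zero gives (a) and does not affect (b) or (c). We keep the untranslated set below.

### Step 5: flatness

As a function of $y$, the sum $P_S(\theta)$ has Fourier coefficients $c_a(\theta)V_a(\theta)$, where
$$V_a(\theta)=|S|^{-1/2}\sum_{b,i,j}e\big(t(b,i,j)\theta+a\cdot Y(b,i,j)\big).$$
By (2), $\|V_a\|_*\le1$. By Parseval in $y$ and (5), we can fix $y$ such that
$$\Big\|P_S-\sum_{a\in A}e(a\cdot y)c_aV_a\Big\|_*\le\delta.$$
Since $|c_a'|\le2\pi m$, replacing $c_a(\theta)$ by $c_a(\theta_k)$, where $k=\lfloor H\theta\rfloor$, costs at most another $\delta$. Thus $P_S$ is within $2\delta$, in $\|\cdot\|_*$, of
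$$q^{-1/2}\sum_{a\in A}\sum_{b\in[q]}e(a\cdot y+bLM\theta)\,c_a(\theta_k)\,\Psi_{a,b}(H\theta)\,U_{a,b}(\theta),\tag{9}$$
where
$$U_{a,b}(\theta)=L^{-1/2}\sum_ie\Big((iM+x_{i,b})\theta+a\cdot y_{i,b}-\frac{\nu_ab\,x_{i,b}}{qH}\Big).$$
The frequencies of $U_{a,b}$ are at least $M-H$ apart. The polynomial $R(\theta)|\Psi_{a,b}(H\theta)|^2$ has degree less than $M-H$ and, by (1), integral $1$. We make four replacements in (9).

*First, discard the pairs $(a,b)$ that belong to no triple active at $\theta$.* For such a pair, $|\Gamma_{a,b}(H\theta)|^2\le G_{a,b}(H\theta)$. The polynomial
$$R(\theta)\,G_{a,b}(H\theta)\,|\hat\phi_a(N_0H\theta)|^2$$
has degree less than $(N+D+1)H\le M-H$. By (2), (1) and (6), the total cost is $O(q^{1/2}|A|\eta)=O(\delta)$.

*Second, replace $U_{a,b}(\theta)$ by $\hat z_\chi(M\theta)$,* where $\chi=\chi_{a,b,n}$ corresponds to the active triple. Put $\zeta=H\theta-n-\nu_ab/q$, so that $|\zeta|\le|\nu_a|/q$. The replacement multiplies the $i$th term of $U_{a,b}$ by
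$$e(-\zeta x_{i,b}/H)=\sum_{l\ge0}\frac{(-2\pi\sqrt{-1}\,\zeta)^l}{l!}\Big(\frac{x_{i,b}}H\Big)^l.$$
For each $l\ge1$, bound $|\zeta|$ pointwise and apply (2), absorbing $(x_{i,b}/H)^l$ into the coefficients. This shows that $\Psi_{a,b}(H\theta)U_{a,b}(\theta)$ changes by $O(|\nu_a|/q)$ in norm on its active set. The total cost is $O(q^{-1/2}\sum_a|\nu_a|)=O(\delta)$.

*Third, replace $\hat z_\chi$ by $\widetilde z_\chi$.* By (1) and (8), the total cost is at most $\delta^2$.

*Fourth, replace $\Psi_{a,b}$ by $\widetilde\Psi_{a,b}$.* We have $|c_a(\theta_k)\widetilde z_\chi|\le\sqrt q$. By (1) and (7), the total cost is $O(q^{3/2}|A|\eta)=O(\delta)$.

The term of each active triple now has modulus
$$q^{-1/2}\,|c_a(\theta_k)|\Big(\frac q{|\nu_a|}\Big)^{1/2}\frac{|\nu_a|^{1/2}}{|c_a(\theta_k)|}\mathbf 1_{E_\chi}(M\theta)=\mathbf 1_{E_\chi}(M\theta).$$
These sets are disjoint, so the whole sum has modulus $\mathbf 1_{E(\theta)}(M\theta)$.

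For a fixed interval $I$ and a fixed measurable set $E$, Fejér's lemma gives
$$\int_IR(\theta)\mathbf 1_{E^c}(M\theta)\,d\theta\longrightarrow|E^c|\int_IR\qquad(M\to\infty).$$
Apply this on the finitely many intervals where $E(\theta)$ is constant. For all large $\ell$, we get $\|1-\mathbf 1_{E(\theta)}(M\theta)\|_*=O(\delta)$. This proves (4).

### Step 6: complexity

If $n>(N'-1)H$, the number of subwords of length $n$ is at most $qLM+n\le(3qL/\varepsilon+1)n$. This is at most $n\log n$ for large $\ell$, since $L$ does not depend on $\ell$.

Suppose $H\le n\le(N'-1)H$. The points with a given $(b,i)$ lie in an interval of length $NH$, which we call a block. Distinct blocks are separated by at least $(N'-1)H$ zeros, so a window of length $n$ meets at most one block.

Put $\Lambda_r=N_0\cdots N_r$, and let $r\ge0$ be least with $\Lambda_rH\ge n$. Then $r\le1+\log_2n$ and $\Lambda_rH\le N_rn$. Cut each block into pieces of length $\Lambda_rH$. Every piece is the indicator of a set
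$$\{jH+s(y'+\psi_b^{(r)}(j)):j\in[\Lambda_r]\}$$
for some $y'\in\mathbb T^m$, where $\psi_b^{(r)}$ is defined like $\psi_b$ with $r$ in place of $\ell$.

The sequence $\psi_b^{(r)}$ takes values in $(q_r^{-1}\mathbb Z/\mathbb Z)^m$, and $q_r$ is even. The piece is therefore determined by $b$ and $\lfloor q_ry'\rfloor\bmod q_r$. There are at most $q\,q_r^m$ different pieces.

A window lies in two consecutive pieces, if we also allow the all-zero piece. Hence the number of subwords is at most $N_rn(1+q\,q_r^m)^2$. By Lemma 5, this is at most $n(\log n)^C$, with $C$ depending only on $\varepsilon$. ∎

## 5. Proof of Theorem A

Let $Ug=g\circ T^{-1}$, and let $\sigma_g$ be the spectral measure of $g$. We use a standard observation. Suppose $g$ is supported on finitely many disjoint Rokhlin towers and is constant on their levels. If the bases have total measure $\beta$, then the $n$th Fourier coefficients of $\sigma_g$ and of
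$$\sum_{\text{towers}}\mu(\text{base})\Big|\sum_jg(\text{level }j)\,e(j\theta)\Big|^2d\theta\tag{10}$$
differ by at most $|n|\beta\|g\|_\infty^2$. Indeed, only points that leave their tower within $|n|$ steps contribute to the difference.

**Construction.** Let $\varepsilon_k=2^{-k-1}$, and let $m_k,C_k$ be the corresponding constants in Proposition 6. We construct words $W_k$ of lengths $h_k$, and put
$$c_k=\lceil\varepsilon_kh_k\rceil,\qquad H_k=h_k+c_k+m_k.$$
At each stage, $h_k$ can be taken as large as we wish. In particular we require $h_k\ge C_k$, $m_k+1\le\varepsilon_kh_k$, and that $c_k$ increases.

Start with $W_0=0$ and $W_1=0^{h_1}$. Given $S_1,\dots,S_{k-1}$, put
$$R_{i,k}=\prod_{j=i}^{k-1}|P_{S_j}|^2\qquad(1\le i\le k),$$
so that $R_{k,k}=1$. This equals $|P_F|^2$, where $F\subset[h_k]$ is the set of positions at which copies of $W_i$ were placed in $W_k$. It is therefore even, has degree less than $h_k$, and has integral $1$.

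Apply Proposition 6 with $\varepsilon_k$, $H_k$ and $R=k^{-1}\sum_{i\le k}R_{i,k}$, obtaining $S_k$. Let $W_{k+1}$ have length $h_{k+1}=\max S_k+h_k$, with copies of $W_k$ starting at the points of $S_k$ and the spacer letter $1$ elsewhere. By (a), these copies are separated by at least $c_k$ spacers.

This is a rank-one construction. It has finite measure, because
$$\frac{h_{k+1}}{|S_k|h_k}\le(1+\varepsilon_k)(1+2\varepsilon_k).$$
Let $T$ be the resulting transformation, with the measure normalized. The spacer runs are unbounded, and $T$ is isomorphic to the subshift generated by the $W_k$ with its empirical measure [AFP].

**Spectrum.** Let $g_i$ be the $L^2$-normalized indicator of the base of the $i$th tower. By (10), $\sigma_{g_i}$ is the weak limit of $R_{i,k}\,d\theta$ as $k\to\infty$. Property (b) gives
$$\int_{\varepsilon_k}^{1-\varepsilon_k}|R_{i,k+1}-R_{i,k}|\le k\varepsilon_k\qquad(i\le k).\tag{11}$$
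Thus $R_{i,k}$ converges in $L^1$ on every compact subset of $\mathbb T\setminus\{0\}$.

Taking $i=k$ in (11) shows that $\sum_k\big||P_{S_k}|^2-1\big|<\infty$ almost everywhere. Each $P_{S_k}$ has finitely many zeros, so $\lim_kR_{i,k}>0$ almost everywhere. Consequently $\sigma_{g_i}$ is equivalent to Lebesgue measure on $\mathbb T\setminus\{0\}$.

We have $g_i=|S_i|^{-1/2}\sum_{t\in S_i}U^tg_{i+1}$. Since $P_{S_i}(0)>0$, the multiplier $P_{S_i}$ is nonzero $\sigma_{g_{i+1}}$-almost everywhere. Hence all the $g_i$ generate the same cyclic subspace. This subspace contains the indicators of all levels of all towers, so it is the whole of $L^2$.

Thus $U$ is equivalent to multiplication by $e(\theta)$ on $L^2(\sigma_{g_1})$. The atom at $0$ corresponds to the constants, and the restriction to $L^2_0$ has simple Lebesgue spectrum.

**Complexity.** In all later words, copies of $W_k$ are separated by at least $c_k$ spacers. Every word of length at most $c_k$ in the subshift is therefore a subword of $1^\infty W_k1^\infty$. In particular,
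$$p(c_k)\le h_k+c_k\le(1+\varepsilon_k^{-1})c_k.$$
Taking $h_k$ so large that $f(c_k)\ge4^kc_k$ gives $p(c_k)/f(c_k)\to0$.

Now let $c_k<n\le c_{k+1}$. A word of length $n$ is a subword of $1^\infty W_{k+1}1^\infty$, so it is determined by a subword of $\mathbf 1_{S_k}$ of length $n+H_k$. Since $H_k\le2n/\varepsilon_k$, property (c) gives
$$p(n)\le(n+H_k)\big(\log(n+H_k)\big)^{C_k}\le n(\log n)^{C_k+1},$$
provided $h_k$ is large in terms of $\varepsilon_k$ and $C_k$. Finally, we take $h_k$ so large that $\omega(n)\ge C_k+1$ for all $n>c_k$. ∎

## 6. Proof of Theorem B

**Construction.** Choose integers $d_i\to\infty$ with $d_0=0$, $d_1=1$ and $d_{i+1}-d_i\in\{0,1\}$. Call $i$ a *growth step* if $d_{i+1}>d_i$.

Let $V_i=\mathbb F_2^{d_i}$, viewed as the first coordinates of $V_{i+1}$, and let $\pi:V_{i+1}\to V_i$ be the projection. For $i\ge1$, give $V_i$ a field multiplication. No compatibility between these multiplications is needed. Fix enumerations $n:V_i\to[2^{d_i}]$ with $n(0)=0$.

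We define words $W_i(x,y)$, for $x,y\in V_i$, of a common length $h_i$. Start with $W_0=0$. For $x',y'\in V_{i+1}$, form the concatenation, in the order given by $n$,
$$W'=\prod_{x\in V_i}W_i\big(x,\pi(y'+xx')\big).$$
If $i$ is not a growth step, put $W_{i+1}(x',y')=W'$. If it is, let $s\in\{0,1\}$ be the last coordinate of $y'$ and put
$$W_{i+1}(x',y')=0\,1^{h_i+s}\;W'\;1^{h_i+3-s}\,0.$$

Each pair $(x,y)$ is used equally often. The words therefore define a cutting and stacking construction with $|V_i|^2$ towers of equal width at stage $i$, in which the added letters label new levels. The total base measures satisfy $\beta_{i+1}=\beta_i/|V_i|$. A growth step multiplies the total mass by at most $1+7\cdot2^{-d_i}$, and the other steps preserve it. So the measure is finite, and we normalize it.

The two-letter partition is generating. To see this, note that every word begins and ends in $0$. The maximal runs of ones then locate the words created at each growth step and reveal their bits $s$. This locates all constituent words at earlier stages. The parameter $x$ of a word is given by its position in the next word. The parameter $y'$ is recovered inductively, because $\pi y'$ is the second parameter of its first constituent. Thus the system is isomorphic to the subshift generated by the words, with an invariant measure.

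**Complexity.** Suppose $h_{i-1}<n\le h_i$. Every word of length $n$ lies in a concatenation of two words from the list
$$W_i(x,y),\qquad 1^{h_i},\qquad 01^{h_i-1},\qquad 1^{h_i-1}0.$$
Also $h_i\le(2^{d_i}+7)h_{i-1}$. Hence
$$p(n)\le2h_i(4^{d_i}+3)^2=O(32^{d_i}n).$$
Since $n\ge i$, we obtain $p=o(f)$ by letting $d_i$ grow so slowly that $32^{d_i}=o(\inf_{n\ge i}f(n)/n)$.

**Absolute continuity.** Let $g$ have mean zero, be supported on the towers of stage $k$, and be constant on their levels. Such functions, as $k$ varies, are dense in $L^2_0$. For $i\ge k$ and $x,c\in V_i$, put
$$A_i(x,c)=\beta_i^{1/2}\,\mathbb E_{y\in V_i}(-1)^{c\cdot y}\sum_{j<h_i}g(\text{level }j\text{ of tower }(x,y))\,e(j\theta),$$
and let $\rho_{i,c}=\mathbb E_x|A_i(x,c)|^2$. These are functions of $\theta$. By Parseval and (10), $\sum_c\rho_{i,c}\,d\theta$ converges weakly to $\sigma_g$.

For $c'\in V_{i+1}$ and $c=\pi c'$, the definition of the words gives
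$$A_{i+1}(x',c')=\varphi_{c'}(\theta)\,|V_i|^{-1/2}\sum_{x\in V_i}e(n(x)h_i\theta)\,(-1)^{c\cdot\pi(xx')}A_i(x,c).\tag{12}$$
Here $\varphi_{c'}=1$ except at growth steps. At a growth step, $|\varphi_{c'}|^2$ is $\cos^2\pi\theta$ or $\sin^2\pi\theta$, according as the last coordinate of $c'$ is $0$ or $1$.

If $c\ne0$, the characters $x'\mapsto(-1)^{c\cdot\pi(xx')}$ are distinct for distinct $x$. Their orthogonality gives
$$\sum_{\pi c'=c}\rho_{i+1,c'}=\rho_{i,c}\qquad(c\ne0).\tag{13}$$
So $\sum_{c\ne0}\rho_{i,c}$ is pointwise nondecreasing in $i$. Its integral is at most $\|g\|_2^2$, so it converges in $L^1$.

For $i>k$, the function $A_i(x,0)$ does not depend on $x$, and (12) gives
$$\rho_{i,0}=\rho_{k+1,0}\,(\cos\pi\theta)^{2(d_i-d_{k+1})}\prod_{j=k+1}^{i-1}\big|P_{[2^{d_j}]}(h_j\theta)\big|^2.$$
The last product has integral $1$ by (1). The continuous function $\rho_{k+1,0}$ vanishes at $0$, because $g$ has mean zero. The factor in front of the product therefore tends to zero uniformly, and $\int\rho_{i,0}\to0$.

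Thus $\sigma_g$ is absolutely continuous. By density, the whole spectrum on $L^2_0$ is absolutely continuous.

**Multiplicity.** For $c\in V_k\setminus\{0\}$, let $g_c$ equal $(-1)^{c\cdot y}$ on the base of each stage-$k$ tower $(x,y)$, and zero elsewhere. If $g=\sum_c\lambda_cg_c$, then $A_i(\cdot,0)=0$ for all $i\ge k$. Equations (12) and (13) give
$$\sigma_g=\beta_k\sum_c|\lambda_c|^2\,d\theta.$$
By polarization, the $g_c$ generate $2^{d_k}-1$ mutually orthogonal cyclic subspaces, each with Lebesgue spectral measure. Since $d_k\to\infty$, the multiplicity is infinite almost everywhere. ∎
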